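\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Wg}{Wg}
\DeclareMathOperator{\re}{Re}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\title{Spectral gap for Haar unitaries in all\\ quasi-exponential dimensional representations}
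\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that boundedly many independent Haar elements of $\SU(n)$ have a spectral gap, as $n\to\infty$, in every nontrivial irreducible representation of dimension at most $\exp(n^A)$, where the exponent $A$ is arbitrary. The number of elements and the gap depend only on $A$. The norm of the Hecke operator is smaller than the trivial bound by a power of the number of elements.

Earlier results give the optimal norm, but require $A<\frac13$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $U_1^{(n)},\dots,U_r^{(n)}$ be independent Haar distributed elements of $\SU(n)$. Each unitary representation $\pi$ of $\SU(n)$ gives a Hecke operator
\[
T_\pi=\sum_{i=1}^r\pi\big(U_i^{(n)}\big)+\pi\big(U_i^{(n)}\big)^{-1},
\]
whose norm is trivially at most $2r$. Our main result improves on this bound in all irreducible representations of quasi-exponential dimension, with no restriction on the exponent.

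\begin{thm}\label{main}
For every $A>0$ there are $c>0$ and $r_0$ with the following property. If $r\ge r_0$, then almost surely, for all large $n$,
\[
\sup_{\substack{\pi\in\widehat{\SU(n)}\setminus\mathrm{triv}\\ \dim\pi\le\exp(n^A)}}\|T_\pi\|\le r^{1-c}.
\]
\end{thm}

For small $A$ more is known: strong convergence shows that $\|T_\pi\|=2\sqrt{2r-1}+o(1)$ for every $r$. Following work of Bordenave and Collins \cite{BC}, this was proved for $A<\frac1{42}$ by Magee and de la Salle \cite{MdlS}, and for $A<\frac13$ by Chen, Garza-Vargas and van Handel \cite{CGVvH}. For general $\pi$, matrix concentration gives a gap once $r$ is of order $\log\dim\pi$ \cite{AW,DS}. In the range of Theorem \ref{main} this means $r\asymp n^A$.

The theorem passes a natural threshold at $A=2$. The tuple depends on only $O(n^2)$ parameters, and concentration of measure takes place at speed $n^2$. Pisier \cite{Pi} showed that strong convergence with arbitrary matrix coefficients breaks down in dimension $\exp(Cn^2)$. The typical representations of $\SU(n)$ only begin at that size, since a regular highest weight forces $\dim\pi\ge2^{n(n-1)/2}$.

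Beyond the threshold, the dimension grows only polynomially with the highest weight, so we reach tensor powers of very large order. Let $\pi_{k,\ell}$ be the restriction of $g\mapsto g^{\otimes k}\otimes\bar g^{\otimes\ell}$ to the orthocomplement of the $\SU(n)$-invariant vectors.

\begin{cor}\label{tpe}
For every $A>0$ there is $c>0$ such that, for every sufficiently large $r$, almost surely, for all large $n$,
\[
\sup_{k+\ell\le\exp(n^A)}\|T_{\pi_{k,\ell}}\|\le r^{1-c}.
\]
\end{cor}

The case $k=\ell$ says that random unitaries form tensor product expanders, in the sense of Hastings and Harrow \cite{HH}, of constant degree and of order $\exp(n^A)$. The results of \cite{CGVvH} reach order $n^{1/3-\e}$. We also obtain the following bound on the efficiency of random gates.

\begin{cor}\label{nets}
For every $A>0$ there is $C$ such that, for every sufficiently large $r$, the following holds almost surely for all large $n$. If $\exp(-n^A)\le\e\le\frac12$, then every element of $\SU(n)$ is within $\e$, in the normalized Hilbert--Schmidt norm, of a word in the $U_i^{(n)}$ and their inverses of length at most
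\[
C\,\frac{n^2\log(1/\e)}{\log r}.
\]
\end{cor}

For small $\e$, a volume count shows that this is optimal in $n$, $\e$ and $r$ simultaneously, up to the value of $C$.

The proof of Theorem \ref{main} takes \cite{MdlS} as the base case of an induction. It has three parts.
\begin{itemize}
\item As in the work of Bourgain and Gamburd \cite{BG}, the main task is to show that the random walk rarely visits a given small ball. We have no Diophantine information. Instead we prove that alternating a walk with a Haar conjugate of another one multiplies the strength of such an estimate by a power of $n$ (Theorem \ref{key}). This requires linearizing a long word far outside the range where Taylor's formula applies. We do so by passing to a reversible Markov chain. The forward--backward martingale argument of Lyons--Zheng \cite{LZ} and Naor--Peres--Schramm--Sheffield \cite{NPSS} then controls the errors.
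\item Character estimates turn these bounds into a bound $(\dim\pi)^{-c}$ on the proportion of large eigenvalues of $T_\pi$. For large representations we refine an argument of Avni, Glazer and Larsen \cite{AGL}.
\item The remaining large eigenvalues are removed by averaging over independent blocks of generators, using the method of Ahlswede and Winter \cite{AW}.
\end{itemize}

Behind these results lies the question of Gamburd, Jakobson and Sarnak \cite{GJS} of whether a Haar generic tuple in a fixed compact group such as $\SU(2)$ has a gap in all representations at once. Such a gap is known for dense tuples with algebraic entries \cite{BG} and, uniformly in the dimension, for specially constructed tuples \cite{ABHHT}. We do not answer that question, because our $r_0$ grows with $A$. Nor do we obtain the constant $2\sqrt{2r-1}$ in the range of Theorem \ref{main}.

\section{Preliminaries}

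Throughout, $G=\SU(n)$ and $n$ is large. On any finite dimensional Hilbert space, $\Tr$ is the trace, $\tr$ is the normalized trace, $\|x\|_p=\tr(|x|^p)^{1/p}$, and $\|x\|$ is the operator norm. Distances, balls and Lipschitz constants for matrices refer to $\|\cdot\|_2$. The letters $c,C$ denote positive constants that may change from line to line. They never depend on $n$, $r$ or $\pi$.

\subsection{Concentration and nets}

If $F:G\to\mathbb R$ is $L$-Lipschitz, then for Haar measure and all $p\ge1$,
\begin{equation}\label{conc}
\E e^{F-\E F}\le e^{CL^2/n^2},\qquad \|F-\E F\|_{L^p}\le CL\sqrt p/n .
\end{equation}
This follows from the logarithmic Sobolev inequality on $G$; see \cite[Theorems 5.16 and 5.17]{Me}.

Let $0<\e\le1$. The unit ball of $\mathbb R^d$ has an $\e$-net of size at most $(3/\e)^d$. The complex $N\times N$ matrices with rank at most $k$ and $\|x\|_2\le1$ have an $\e$-net of size at most
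\begin{equation}\label{lowrank}
(3/\e)^{CkN},
\end{equation}
by \cite[Lemma 3.1]{CP} applied to real and imaginary parts.

\subsection{Characters}

By a \emph{character} we mean a convex combination $\psi=\sum_\pi p_\pi\tr\pi$, possibly infinite, of normalized irreducible characters. Products of characters are characters. Examples are $|\tr g|^{2T}$ for $T\in\N$, and, for $\beta>0$,
\begin{equation}\label{poisson}
\exp(-\beta\|g-1\|_2^2)=e^{-2\beta}\sum_{k\ge0}\frac{(2\beta)^k}{k!}(\re\tr g)^k .
\end{equation}

A \emph{measure} will be a finitely supported probability measure on $G$. If $\nu$ is a symmetric measure, then $\pi(\nu^{*2})$ is a positive operator for every $\pi$. Hence, for every character $\psi$ and every $x\in G$,
\begin{equation}\label{translate}
\Big|\int\psi(xg)\,d\nu^{*2}(g)\Big|\le\nu^{*2}(\psi).
\end{equation}
We will also use that $\sum_{\pi\in\widehat G}(\dim\pi)^{-1}\le2$ for large $n$ \cite[Theorem 2]{GLM}.

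\section{Small ball results}

For $K,h\ge1$ define a radius and a character by
\[
\delta_K(h)=\exp\big(-K(1+h/n^2)\big),\qquad
\varphi_{K,h}(g)=\exp\Big(-\frac{h\,\|g-1\|_2^2}{\delta_K(h)^2}\Big).
\]
The radius is of constant order as long as $h\le n^2$. The function $\varphi_{K,h}$ decreases when $K$ increases.

\begin{lem}\label{balls}
If $\nu$ is symmetric and $\nu^{*2}(\varphi_{K,h})\le e^{-h}$, then $\nu(B)\le e^{-h/4}$ for every ball $B\subset M_n(\C)$ of radius $\delta_K(h)/3$.
\end{lem}

\begin{proof}
For $a,b\in B\cap G$ we have $\varphi_{K,h}(a^{-1}b)\ge e^{-4h/9}$. Hence $\nu(B)^2\le e^{-5h/9}$.
\end{proof}

Given symmetric measures $\nu_1,\nu_2$, define the \emph{alternating word}
\[
W_j=a_1\,tb_1t^{-1}\,a_2\,tb_2t^{-1}\cdots a_j\,tb_jt^{-1}.
\]
Here all variables are independent, $a_i$ has law $\nu_1^{*2}$, $b_i$ has law $\nu_2^{*2}$, and $t$ is Haar distributed in $G$. The following estimate drives the induction.

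\begin{thm}\label{key}
For every $K\ge1$ there are $\e>0$ and $K'\ge K$ such that the following holds whenever $n,h\ge K'$. Let $j$ be the power of two with
\[
\tfrac\e2\min(h,n^2)<j\le\e\min(h,n^2).
\]
If $\nu_1,\nu_2$ are symmetric measures with $\nu_i^{*2}(\varphi_{K,h})\le e^{-h}$, then
\[
\E\,\varphi_{K',H}(W_j)\le e^{-H}\qquad\text{for all }h\le H\le\e jh .
\]
\end{thm}

The point is that $K'$ does not depend on $j$, although the single variable $t$ occurs $2j$ times. In the small ball estimates for a fixed word in \cite{AGL}, by contrast, the exponent deteriorates with the length of the word.

We deduce Theorem \ref{main} from Theorem \ref{key} in \S\ref{sec:char}--\ref{sec:main}. Theorem \ref{key} is proved in \S\ref{sec:rev}--\ref{sec:key}.

\section{Character estimates}\label{sec:char}

Avni, Glazer, Keevash and Lifshitz \cite{AGKL} bound all irreducible characters in terms of $\tr g$ alone. When $|\tr g|$ is of constant order, their exponent is necessarily of order $1/\log n$. We need a constant exponent, and we obtain it under hypotheses on $g$ that depend on $\dim\pi$.

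\begin{prop}\label{small}
For every $B\ge1$ there is $c>0$ such that the following holds. Let $\pi$ be a nontrivial irreducible representation with $H=\log\dim\pi\le Bn^2$. If $|\tr g|\le\min\big(\frac12,(H/n^2)^{1/12}\big)$, then $|\tr\pi(g)|\le2e^{-cH}$.
\end{prop}

\begin{proof}
Write the highest weight as $\sum_ka_k\omega_k$, where the $\omega_k$ are the fundamental weights, and put $m=\lfloor n/2\rfloor$. Dimension is monotone and submultiplicative under addition of highest weights. Passing to the dual if necessary, we may assume that the representation with highest weight $\sum_{k\le m}a_k\omega_k$ has dimension at least $e^{H/2}$.

Let $y=x^{-1}gx$ with $x$ Haar distributed, and let $\Delta_k(y)$ be its $k$-th leading principal minor. For a unit highest weight vector $v$ we have $\langle\pi(y)v,v\rangle=\prod_k\Delta_k(y)^{a_k}$. Schur's lemma and $|\Delta_k|\le1$ give
\[
|\tr\pi(g)|\le\E F,\qquad F=\prod_{k\le m}|\Delta_k(y)|^{a_k}.
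\]

\emph{The dimension.} Let $q$ run over the powers of two up to $m$. Let $b_q$ be the sum of the $a_k$ with $q\le k<2q$ and $k\le m$, and put $m_q=\max(q,b_q)$. This part of the weight is a Young diagram with $b_q$ columns and at most $2q$ rows. Its representation embeds in a product of exterior powers, and also in a product of symmetric powers. So its dimension is at most the smaller of $(en/q)^{2qb_q}$ and $\binom{n+b_q}{b_q}^{2q}$. It follows that $H\le C_*(\Sigma_1+\Sigma_2)$ for an absolute constant $C_*\ge2$, where
\[
\Sigma_1=\sum_{m_q\le n}qb_q\log\frac n{m_q},\qquad \Sigma_2=\sum_qqn\log\Big(1+\frac{b_q}n\Big).
\]
Put $L=2C_*\max(1,n^2/H)$. The terms of $\Sigma_1$ with $m_q\le n/L$ add up to at most $2n^2L^{-2}\log L\le H/(2C_*)$. Let $Q=\{q:n/L<m_q\le n\}$, and let $\Sigma_1'$ be the part of $\Sigma_1$ indexed by $Q$. Then
\begin{equation}\label{dimbound}
H\le2C_*(\Sigma_1'+\Sigma_2),\qquad\sum_{q\in Q}qb_q\le2\Sigma_2 .
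\end{equation}

\emph{First bound on $\E F$.} For $q\in Q$ put $u_q=\max(|\tr g|,\sqrt{m_q/n})$. The hypothesis on $g$ gives $u_q\le C(m_q/n)^{1/12}$. For $q/2<i\le q$, let $Y_i$ be the Euclidean norm of the first $2q$ entries of the $i$-th column of $y$. We have
\begin{equation}\label{entries}
\E|y_{ii}|^2\le|\tr g|^2+\frac1n,\qquad \E|y_{ki}|^2=\frac{1-\E|y_{ii}|^2}{n-1}\quad(k\ne i),
\end{equation}
so $\E Y_i\le Cu_q$. By Hadamard's inequality,
\[
\log F\le\sum_{q\in Q}\ \sum_{q/2<i\le q}b_q\log Y_i\le\sum_{q\in Q}\ \sum_{q/2<i\le q}b_q\Big(\log u_q+\frac{Y_i}{u_q}\Big).
\]
The $Y_i$ involve distinct columns. As a function of $x$, the sum of the terms $b_qY_i/u_q$ therefore has squared Lipschitz constant at most $4n\sum_Qqb_q^2/u_q^2\le8n^2\Sigma_2$. Its mean is at most $C\Sigma_2$. By \eqref{conc},
\begin{equation}\label{first}
\E F\le\exp(-\Sigma_1'/24+C\Sigma_2).
\end{equation}

\emph{Second bound on $\E F$.} Let $y_0$ be the upper left $m\times m$ corner of $y$, let $M=y_0^*y_0$, and put $\lambda_i=\sum_{i\le k\le m}a_k$. Hadamard's inequality gives $F\le\prod_iM_{ii}^{\lambda_i/2}$. By \eqref{entries} we have $\E\tr M\le\frac58+\frac1n$, so $\tr M\le\frac23$ outside an event of probability $e^{-cn^2}$. When $\tr M\le\frac23$, at least $m/5$ eigenvalues of $1-M$ are at least $\frac16$.

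Condition on such a spectrum. Then $M_{ii}=\langle D\xi_i,\xi_i\rangle$ for a fixed matrix $D$ and a uniformly random orthonormal basis $(\xi_i)$ of $\C^m$. Let $i\le m/10$ and condition also on $\xi_1,\dots,\xi_{i-1}$. Then $1-M_{ii}\ge X/6$, where $X$ is the squared norm of the projection of a uniform unit vector of $\C^{m'}$ onto $\C^k$, for some $m'\le n$ and $k\ge m/10$. Write $X=\Gamma_k/\Gamma_{m'}$ with Gamma variables, where $X$ is independent of $\Gamma_{m'}$. Jensen's inequality gives $\E e^{-sX}\le\E e^{-s\Gamma_k/m'}\le(1+s/n)^{-k}$. Hence
\begin{equation}\label{second}
\E F\le e^{-cn^2}+\prod_{i\le m/10}\Big(1+\frac{\lambda_i}{12n}\Big)^{-m/10}\le e^{-cn^2}+e^{-c\Sigma_2}.
\end{equation}
The last step uses that $\lambda_i$ is non-increasing and that $b_q\le\lambda_i$ for $i\le q$.

If $\Sigma_2\le c'H$ with $c'$ small enough, we conclude by \eqref{dimbound} and \eqref{first}. Otherwise we conclude by \eqref{second}.
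\end{proof}

The next argument follows \cite[\S3]{AGL}. We choose the cut at random in order to avoid a factor $n^{n^2}$.

\begin{prop}\label{large}
For every $0<\gamma<1$ there are $c,C>0$ such that the following holds. Let $0<\eta\le1$, and suppose that no disc of radius $\eta$ contains more than $(1-\gamma)n$ eigenvalues of $g$. Then for every irreducible $\pi$,
\[
|\tr\pi(g)|\le(C/\eta)^{n^2}(\dim\pi)^{-c}.
\]
\end{prop}

\begin{proof}
Let $x_1,\dots,x_n$ be the eigenvalues and $k_0=\lceil\gamma n/4\rceil$. Consider the interval between the $k_0$-th smallest and the $k_0$-th largest of their real parts, and the analogous interval for the imaginary parts. By hypothesis one of the two, say the first, has length at least $\eta$. Averaging $\sum_a\log|\re x_a-u|$ over $u$ in this interval, we find a point $u$ in it with $\prod_a|\re x_a-u|\ge(\eta/2e)^n$. The set $I=\{a:\re x_a<u\}$ and its complement both have at least $\gamma n/4$ elements, and
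\[
\prod_{a\in I,\,b\notin I}|x_a-x_b|\ge(\eta/4e)^{n^2}.
\]

Let $\Lambda$ be the highest weight, $l_i=\Lambda_i+n-i$ and $k=|I|$. Expand the numerator $\det(x_a^{l_i})$ of Weyl's character formula along the rows in $I$. This writes $\Tr\pi(g)\prod_{a\in I,b\notin I}(x_a-x_b)$ as a signed sum, over the $k$-element sets $S\subset\{1,\dots,n\}$, of irreducible characters of $\U(k)\times\U(n-k)$. Bounding each of them by its degree and using Weyl's dimension formula, we get
\[
|\tr\pi(g)|\le2^n(4e/\eta)^{n^2}\max_S\prod_{i\in S,\,i'\notin S}\frac n{|l_i-l_{i'}|}.
\]
Put $d(i,i')=\log(1+|l_i-l_{i'}|/n)$. We have $|l_i-l_{i'}|\ge|i-i'|$ and $\prod_{i<i'}\frac{2n}{i'-i}\le C^{n^2}$. It follows that
\[
\prod_{i\in S,\,i'\notin S}\frac n{|l_i-l_{i'}|}\le C^{n^2}\exp\Big(-\!\!\sum_{i\in S,\,i'\notin S}\!\!d(i,i')\Big),\qquad
\dim\pi\le C^{n^2}\exp\Big(\sum_{i<i'}d(i,i')\Big).
\]
Finally, $d$ is a metric, and both $S$ and its complement have at least $\gamma n/4$ elements. Averaging the triangle inequality shows that the first sum is at least $c\gamma$ times the second.
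\end{proof}

\section{A criterion for spectral gap}

For $U\in G^r$ let $\mu_U$ be the uniform measure on the multiset $\{U_i^{\pm1}\}$, so that $T_\pi=2r\,\pi(\mu_U)$. From now on $U$ is Haar distributed. An event holds \emph{with high probability} if the probabilities of its failure are summable in $n$.

\begin{defn}
A \emph{family} $\F$ consists, for each large $n$, of a set of pairs $(\psi,h)$, where $\psi$ is a character and $h\ge n^{1/300}$. It is \emph{thin} if there is a constant $C_\F$ such that, for every sufficiently large $r$, with high probability
\begin{equation}\label{thin}
\mu_U^{*2\ell}(\psi)\le e^{-h}\qquad\text{for all }(\psi,h)\in\F\text{ and all }\ell\ge C_\F\,h/\log r .
\end{equation}
\end{defn}

The union of two thin families is thin. Thinness is preserved if every $h$ is multiplied by a fixed constant less than one, or if the characters are replaced by pointwise smaller ones.

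\begin{prop}\label{criterion}
Let $\Pi_n$ be sets of irreducible representations and $c_0>0$. Suppose that $\{(\tr\pi,\,c_0\log\dim\pi):\pi\in\Pi_n\}$ is thin. Then there is $c>0$ such that, for every sufficiently large $r$, with high probability $\|\pi(\mu_U)\|\le r^{-c}$ for all $\pi\in\Pi_n$.
\end{prop}

New thin families are produced from old ones as follows.

\begin{prop}\label{transfer}
Let $\F$ be thin, and let $\F'$ be a family with $n^{O(1)}$ members. Suppose that for every $(\psi',h')\in\F'$ there are $(\psi,h)\in\F$ and $j\ge1$ with $jh\le Ch'$, such that for all symmetric measures $\nu_1,\nu_2$,
\[
\max_i\nu_i^{*2}(\psi)\le e^{-h}\quad\Longrightarrow\quad\E\,\psi'(W_j)\le e^{-h'} .
\]
Then $\{(\psi',0.9h'):(\psi',h')\in\F'\}$ is thin.
\end{prop}

Both proofs use the same construction, starting from a thin family $\F$. Let $r$ be large and $m=\lfloor\sqrt r\rfloor$. Split $m^2$ of the $U_i$ into $m$ blocks of size $m$, with associated measures $\mu_1,\dots,\mu_m$. Let $\Omega_b$ be the event that block $b$ satisfies \eqref{thin}, with $m$ in place of $r$. This event is invariant under conjugation of the block, and $\Omega=\bigcap_b\Omega_b$ holds with high probability.

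Put $\theta=m^{-\tau}$, where $\tau>0$ is a small constant. For a representation $\pi$, define the projections
\[
P_b=\mathbf 1_{\Omega_b}\cdot\mathbf 1_{(\theta,\infty)}\big(|\pi(\mu_b)|\big).
\]
At most $2m$ of the $U_i$ are left over. So on $\Omega$ we have
\begin{equation}\label{dom}
\pm\pi(\mu_U)\le\theta+\frac2m+\frac1m\sum_bP_b .
\end{equation}
Given $(\psi,h)\in\F$, put $\ell=\lceil C_\F h/\log m\rceil$. For large $n$,
\begin{equation}\label{proj}
P_b\le\theta^{-2\ell}\mathbf 1_{\Omega_b}\pi(\mu_b)^{2\ell}\le e^{4\tau C_\F h}\,\mathbf 1_{\Omega_b}\pi(\mu_b)^{2\ell}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{criterion}]
Let $\pi\in\Pi_n$ and $D=\dim\pi$. For small $\tau$, \eqref{proj} and \eqref{thin} give $\tr P_b\le D^{-c_0/2}$. By Schur's lemma $\E P_b$ is a scalar, so it is at most $D^{-c_0/2}$. With $e^s=D^{c_0/2}$ we get $\E e^{sP_b}\le2$. Independence and the Golden--Thompson inequality give $\E\Tr\exp(s\sum_bP_b)\le2^mD$. Hence
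\[
\prob\Big(\Big\|\sum_bP_b\Big\|\ge8/c_0\Big)\le2^mD^{-3}.
\]
Since $D\ge n$ and $\sum_\pi(\dim\pi)^{-1}\le2$, this is summable over $\pi$ and $n$. We conclude by \eqref{dom}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{transfer}]
Fix $(\psi',h')$ and the corresponding $\psi,h,j$, and write $\psi'=\sum_\pi p_\pi\tr\pi$. Let $N_\pi$ be the proportion of eigenvalues of $|\pi(\mu_U)|$ that exceed $\theta+4/m$. On $\Omega$, \eqref{dom} shows that $N_\pi$ is at most twice the proportion of eigenvalues of $\sum_bP_b$ that exceed $2$.

The operator $\sum_bP_b$ has the same nonzero spectrum as the block matrix $(P_bP_{b'})_{b,b'}$. This matrix is at most $1+O$, where $O$ is its off-diagonal part. So the number of its eigenvalues above $2$ is at most $\Tr O^{2j}$. The triangle inequality for the Schatten norm gives, on $\Omega$,
\[
N_\pi\le2m^{4j-2}\sum_{b\ne b'}\tr\big((P_bP_{b'})^j\big).
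\]
The quantity $\tr((XY)^j)$ is increasing in each of the positive operators $X$ and $Y$, so we may insert \eqref{proj}. Conjugating block $b'$ by an independent Haar element does not change the joint law of the blocks. The hypothesis, with $\nu_1=\mu_b^{*\ell}$ and $\nu_2=\mu_{b'}^{*\ell}$, therefore gives
\[
\E\Big[\mathbf 1_\Omega\sum_\pi p_\pi N_\pi\Big]\le2m^{4j}e^{8\tau C_\F jh}e^{-h'}\le e^{-0.98h'}
\]
if $\tau$ is small and $n$ is large. Here we used $jh\le Ch'$ and $h\ge n^{1/300}$.

By Markov's inequality, with high probability $\sum_\pi p_\pi N_\pi\le e^{-0.95h'}$ for all members of $\F'$. On this event,
\[
\mu_U^{*2\ell'}(\psi')\le(\theta+4/m)^{2\ell'}+e^{-0.95h'}\le e^{-0.9h'}
\]
for all $\ell'\ge Ch'/\log r$.
\end{proof}

\section{Proof of Theorem \ref{main} from Theorem \ref{key}}\label{sec:main}

We start from the following consequence of \cite[Corollary 1.2]{MdlS}. For every large $r$, with high probability,
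\begin{equation}\label{base}
\|\pi(\mu_U)\|\le r^{-1/3}\quad\text{for all nontrivial irreducible $\pi$ with }\dim\pi\le\exp(n^{1/50}).
\end{equation}
The cited statement is an almost sure one. Taking the tuples for different $n$ independent, the Borel--Cantelli lemma shows that the failure probabilities are summable.

\subsection{Small balls}

\begin{lem}\label{gauss}
For every $A>0$ there is $K$ such that the family
\[
\{(\varphi_{K,h},h):h\in\N,\ n^{1/200}\le h\le n^A\}
\]
is thin.
\end{lem}

\begin{proof}
First let $A=\frac1{60}$ and $K=1$. Then $\varphi_{1,h}$ is the character \eqref{poisson} with $7h\le\beta\le8h$. By \eqref{conc}, the trivial representation has weight $\int_G\varphi_{1,h}\le e^{-\beta}$ in it. The terms with $k>n^{1/55}$ have total weight at most $\exp(-n^{1/55})$. Every nontrivial representation occurring in the other terms is covered by \eqref{base}. So for $\ell\ge3h/\log r$,
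\[
\mu_U^{*2\ell}(\varphi_{1,h})\le e^{-7h}+\exp(-n^{1/55})+r^{-2\ell/3}\le e^{-h}.
\]

Now suppose that the lemma holds for some $A\ge\frac1{60}$ and $K$, and take $\e,K'$ from Theorem \ref{key}. Let $H$ be an integer with $n^A<H\le n^{A+1/100}$. Let $h$ be the least integer with $\e^2h\min(h,n^2)\ge4H$. Then $n^{1/200}\le h\le n^A$, and the integer $j$ of Theorem \ref{key} satisfies $h\le2H\le\e jh\le CH$. By Theorem \ref{key} and Proposition \ref{transfer}, the pairs $(\varphi_{K',2H},1.8H)$ form a thin family. Since $\varphi_{2K'+1,H}\le\varphi_{K',2H}$, the lemma holds for $A+\frac1{100}$ with the constant $2K'+1$. Finitely many such steps reach any $A$.
\end{proof}

\subsection{Traces}

Proposition \ref{small} requires the trace to be small, and not only bounded away from modulus one. Boundedly many further applications of Proposition \ref{transfer} achieve this.

\begin{lem}\label{traces}
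There is $\kappa>0$ such that the family
\[
\big\{\big(|\tr|^{2T},\ \tfrac13T\log(n^2/T)\big):T\in\N,\ n^{1/200}\le T\le\kappa n^2\big\}
\]
is thin.
\end{lem}

\begin{proof}
Call $u>0$ \emph{admissible} if, for some $\kappa>0$, the pairs $(|\tr|^{2T},2uT)$ with $n^{1/200}\le T\le\kappa n^2$ form a thin family.

Take $K$ from Lemma \ref{gauss} with $A=2$, and put $\eta=e^{-2K}/6$. If $|\tr g|\ge1-\eta^2/2$, then $g$ is within $\eta$ of a scalar of modulus one. Such $g$ are covered by boundedly many balls of radius $2\eta$. By Lemma \ref{balls} with $h=T\le n^2$, with high probability
\[
\mu_U^{*2\ell}(|\tr|^{2T})\le(1-\eta^2/2)^{2T}+Ce^{-T/4}\qquad\text{for }\ell\ge CT/\log r .
\]
So some $u>0$ is admissible.

Suppose now that $\nu_i^{*2}(|\tr|^{2T})\le e^{-2uT}$, and write $\|\cdot\|_{(T)}$ for the $L^{2T}$ norm of a random variable. By \eqref{translate}, the normalized trace of any nonempty product of distinct $a_i$, or of distinct $b_i$, has norm at most $e^{-u}$. The function $t\mapsto\tr W_j$ is $2j$-Lipschitz. If $\E_t$ denotes integration over $t$, then \eqref{conc} gives
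\begin{equation}\label{trconc}
\|\tr W_j\|_{(T)}\le\|\E_t\tr W_j\|_{(T)}+Cj\sqrt T/n .
\end{equation}
For $j=1$ we have $\E_t\tr W_1=\tr a_1\tr b_1$. Hence $\|\tr W_1\|_{(T)}\le e^{-5u/3}$ if $T/n^2$ is small enough in terms of $u$. By Proposition \ref{transfer}, if $u$ is admissible then so is $3u/2$. In particular $u=7$ is admissible, and we use this value from now on.

Take $j=\lceil\frac14\log(n^2/T)\rceil$. For $\alpha\in S_j$ let $\#\alpha$ be the number of its cycles and $|\alpha|=j-\#\alpha$. Let $\tr_\alpha$ denote the product of normalized traces along the cycles of $\alpha$. With a suitable $j$-cycle $\zeta$, the Weingarten formula \cite[Lecture 23]{NS} reads
\[
\E_t\tr W_j=\sum_{\alpha,\beta\in S_j}\Wg(\alpha^{-1}\beta)\,n^{\#\alpha+\#(\beta^{-1}\zeta)-1}\,\tr_\alpha(a)\,\tr_{\beta^{-1}\zeta}(b).
\]
Since $n^2\ge12j^{7/2}$, we have $|\Wg(\alpha)|\le2\cdot4^jn^{-j-|\alpha|}$ by \cite[Theorem 3.2 and Lemma 3.3]{CM}. Put
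\[
d=|\alpha|+|\alpha^{-1}\beta|+|\beta^{-1}\zeta|-(j-1)\ge0 .
\]
The term indexed by $(\alpha,\beta)$ contains at least $j-d$ traces, and they are independent. Its norm is therefore at most $2\cdot4^jn^{-d}e^{-7(j-d)}\le2(4e^{-7})^jj^{-d}$.

The sum $\sum_{\alpha,\beta}j^{-d}$ is the same for each of the $(j-1)!$ cycles $\zeta$ of length $j$. Its total over all $\zeta\in S_j$ is
\[
j^{j-1}\Big(\sum_\alpha j^{-|\alpha|}\Big)^3=j^{j-1}\prod_{i<j}(1+i/j)^3\le j^{j-1}8^j .
\]
So $\sum_{\alpha,\beta}j^{-d}\le(8e)^j$, and $\|\E_t\tr W_j\|_{(T)}\le2(32e^{-6})^j\le e^{-j}$. By \eqref{trconc}, $\|\tr W_j\|_{(T)}\le(T/n^2)^{1/5}$ if $T/n^2$ is small enough. Proposition \ref{transfer}, with $h=14T$ and $h'=\frac25T\log(n^2/T)$, finishes the proof.
\end{proof}

\subsection{Irreducible characters}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $A\ge3$. Take $K$ from Lemma \ref{gauss} and $\kappa\le2^{-12}$ from Lemma \ref{traces}. We work on the event that \eqref{thin} holds for both families. Let $\pi$ be irreducible with $n^{1/50}\le H=\log\dim\pi\le n^A$. Let $g$ have law $\mu_U^{*2\ell}$, where $\ell\ge CH/\log r$. We claim that
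\begin{equation}\label{claim}
\E|\tr\pi(g)|\le e^{-cH}.
\end{equation}
This says that the hypothesis of Proposition \ref{criterion} holds for these $\pi$. Together with \eqref{base} and the Borel--Cantelli lemma, it proves the theorem. Let $B\ge2$ be a constant, which is fixed in the first case below.

\textbf{Case 1: $H\ge Bn^2$.} Put $h=\lceil H/B\rceil\ge n^2$ and $\eta=\delta_K(h)/6$. Suppose that more than $(1-\gamma)n$ eigenvalues of $g$ lie in a disc of radius $\eta$. Then $g$ is within $\eta$ of $z+R$, where $z$ is a scalar with $|z|\le2$, and $R$ has norm at most $3$ and rank at most $\gamma n$. By \eqref{lowrank}, such $g$ are covered by $\exp(C\gamma Kh)$ balls of radius $2\eta$, with $C$ absolute. Fix $\gamma$ so that $C\gamma K\le\frac18$. By Lemma \ref{balls}, these $g$ have probability at most $e^{-h/8}$.

For all other $g$, Proposition \ref{large} gives $|\tr\pi(g)|\le\exp(Ch-cH)$, where $c$ and $C$ depend only on $K$. Taking $B$ large proves \eqref{claim}.

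\textbf{Case 2: $H<Bn^2$.} Put $H_0=\min(H,\kappa n^2)$. Choose an integer $T\le H_0$ with $H_0/2\le T\log(n^2/T)\le H_0$. Then $T\ge n^{1/200}$. Lemma \ref{traces} and Markov's inequality give
\[
\prob\big(|\tr g|>(H_0/n^2)^{1/12}\big)\le(T/n^2)^{T/6}\le e^{-H_0/12}.
\]
Proposition \ref{small} applies to all other $g$, and \eqref{claim} follows.
\end{proof}

\section{Proof of Corollaries \ref{tpe} and \ref{nets}}

\begin{proof}[Proof of Corollary \ref{tpe}]
By Weyl's dimension formula, every irreducible constituent of $\pi_{k,\ell}$ has dimension at most $(1+k+\ell)^{n^2}$. Apply Theorem \ref{main} with $A+3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nets}]
Let $x\in G$ and $T=\lceil C_1n^2\e^{-2}\log(1/\e)\rceil$, with $C_1$ a large constant. Consider
\[
p(g)=\big(1-\tfrac14\|g-x\|_2^2\big)^T=2^{-T}\big(1+\re\tr x^{-1}g\big)^T .
\]
Outside the ball of radius $\e$ about $x$ we have $p\le e^{-T\e^2/4}$. A ball of radius $\e/2$ centered in $G$ has Haar measure at least $(\e/12)^{2n^2}$. Hence $\int_Gp\ge(\e/12)^{2n^2}e^{-T\e^2/8}\ge2e^{-T\e^2/4}$.

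The function $p$ lies in the translation invariant space of polynomials of degree at most $T$ in the real and imaginary parts of the entries. This space has dimension $D\le\binom{2n^2+T}{T}\le\e^{-Cn^2}$. On it we have $\|f\|_{L^\infty}\le\sqrt D\,\|f\|_{L^2}$. Theorem \ref{main} with $A+3$ therefore gives
\[
\Big|\mu_U^{*\ell}(p)-\int_Gp\Big|\le r^{-c\ell}\sqrt D .
\]
For $\ell=\lceil Cn^2\log(1/\e)/\log r\rceil$ the right side is less than $e^{-T\e^2/4}$. So the support of $\mu_U^{*\ell}$ meets the ball.
\end{proof}

\section{Reversible random walks}\label{sec:rev}

In this section and the next, the constants $c,C,C_0$ are absolute.

Fix symmetric measures $\nu_1,\nu_2$ and a power of two $j$. A \emph{letter} is a quadruple $s=(a',b',b'',a'')$, drawn from $\mathbf p=\nu_1\otimes\nu_2\otimes\nu_2\otimes\nu_1$. Put
\[
s(t)=a'\,tb'b''t^{-1}\,a'',\qquad\bar s=(a''^{-1},b''^{-1},b'^{-1},a'^{-1}).
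\]
Then $\bar s(t)=s(t)^{-1}$ and $\mathbf p(\bar s)=\mathbf p(s)$. A \emph{word} $w$ is a sequence of $j$ letters, and $w(t)=s_j(t)\cdots s_1(t)$. Unless stated otherwise, $w$ has law $\PP=\mathbf p^{\otimes j}$. For Haar distributed $t$ and any character $\psi$, cyclic invariance gives $\E\psi(w(t))=\E\psi(W_j)$.

Fix $t_1\in G$. For $1\le i\le j$ put
\[
V_{2i-1}=a_i''\,s_{i-1}(t_1)\cdots s_1(t_1),\qquad V_{2i}=t_1b_i'b_i''t_1^{-1}\,V_{2i-1},
\]
and define an operator on $M_n(\C)$ by
\[
S_w=\sum_{k=1}^{2j}(-1)^k\Ad(V_k^{-1}).
\]
This is the derivative at $Z=0$ of the map $Z\mapsto w(t_1)^{-1}w(e^Zt_1)$.

\begin{prop}\label{flat}
Let $H\ge1$, $0<\delta\le1$, $\sigma=\sqrt{\delta/j}$ and $\varphi(g)=\exp(-H\|g-1\|_2^2/\delta^2)$. Let $Z_1,Z_2\in\mathfrak{su}(n)$ have operator norm at most $3\sigma$, and put $t_2=e^{Z_2}e^{-Z_1}t_1$. Suppose that
\[
q:=\E\,\varphi(w(t_1))\,\varphi(w(t_2))\ge e^{-3H}.
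\]
Then, for independent words $w,\tilde w$ and $S=S_w-S_{\tilde w}$,
\[
\prob\Big(\|S\|_4\le C_0\sqrt j\ \text{ and }\ \|S(Z_2-Z_1)\|_2\le C_0\delta\Big)\ge e^{-101H}.
\]
\end{prop}

Taylor's formula bounds the error of linearization only by $Cj^2\sigma^2=Cj\delta$. The proposition removes the factor $j$, which is what makes Theorem \ref{key} valid for balls of constant radius. It rests on two lemmas.

\subsection{A change of measure}

Let $X=M_n(\C)\oplus M_n(\C)$, with the Euclidean norm $|(x,x')|^2=\|x\|_2^2+\|x'\|_2^2$. The group $G^2\subset X$ acts on $X$ isometrically by left multiplication. Write $\mathbf s=(s(t_1),s(t_2))$, and similarly for words. Put
\[
\Phi(\mathbf g)=\E\exp\big(-H|\mathbf g-\mathbf u|^2/\delta^2\big),
\]
where $\mathbf u$ is a product of $2j$ independent letters.

We consider Markov chains $x_0,x_1,\dots$ whose $i$-th transition carries a label $s_i$. Such a chain is \emph{reversible} if $(x_0,s_1,x_1)$ and $(x_1,\bar s_1,x_0)$ have the same law. In particular it is then stationary. The chain in the next lemma is a Doob transform.

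\begin{lem}\label{doob}
There is a reversible chain on $X$, labeled by letters, such that the law $\QQ$ of its first $j$ labels satisfies
\[
\sum_w\QQ(w)\log\frac{\QQ(w)}{\PP(w)}+\sum_w\QQ(w)\log\frac1{\Phi(\mathbf w)}\le4\log\frac1q .
\]
\end{lem}

\begin{proof}
On $L^2(X)$ let $Mf(x)=\sum_s\mathbf p(s)f(\mathbf sx)$. This contraction has the form $M_1M_2^2M_1$ with $M_1,M_2$ self-adjoint, so it is a positive operator. Let $\phi$ be the unit vector proportional to $\exp(-2H|x-1|^2/\delta^2)$, where $1$ is the identity of $G^2$. A Gaussian integral gives
\[
\int\phi(x)\phi(\mathbf gx)\,dx=\exp(-H|\mathbf g-1|^2/\delta^2).
\]
Put $f=M^j\phi$, a positive function. Since the metric on $G^2$ is bi-invariant, $\int f(x)f(\mathbf gx)\,dx=\Phi(\mathbf g)$. The numbers $m_k=\langle M^k\phi,\phi\rangle$ are the moments of a probability measure on $[0,1]$, and $m_j=q$. By log-convexity,
\[
m_{2j+1}\ge q^3,\qquad m_{2j+1}/m_{2j}\ge q^{1/j}.
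\]

Let $x_0$ have density $f\cdot Mf/m_{2j+1}$. From the state $x$, choose the label $s$ with probability $\mathbf p(s)f(\mathbf sx)/Mf(x)$ and move to $\mathbf sx$. The density of $(x_0,s_1)$ is $\mathbf p(s)f(x)f(\mathbf sx)/m_{2j+1}$, so the chain is reversible. With respect to the measure $\PP(w)f(x_0)f(\mathbf wx_0)\,dx_0$, the law of $(x_0,w)$ has density
\[
\frac1{m_{2j+1}}\prod_{i=1}^{j-1}\frac{f(x_i)}{Mf(x_i)} .
\]
By stationarity and Jensen's inequality, the expected logarithm of each factor in the product is at most $\log(m_{2j}/m_{2j+1})$. So the expected logarithm of the density is at most $4\log(1/q)$. By the log-sum inequality, this relative entropy can only decrease when we integrate out $x_0$. The reference measure then becomes $\PP(w)\Phi(\mathbf w)$, which gives the lemma.
\end{proof}

\subsection{Diffusive bounds}

For a random matrix $Y$ put $\nn Y_p=(\E\|Y\|_p^p)^{1/p}$. The next lemma is the argument of \cite{LZ,NPSS}.

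\begin{lem}\label{markov}
Consider a reversible chain. Let $\omega$ be a bounded matrix valued function of a transition, which changes sign when the transition is reversed. Let $\omega_i$ be its value on the $i$-th transition. Then for $p\in\{2,4\}$,
\[
\nn{\omega_1+\dots+\omega_J}_p\le C\sqrt J\,\nn{\omega_1}_p .
\]
\end{lem}

\begin{proof}
Let $m(x)=\E[\omega_1\mid x_0=x]$. By reversibility, $\E[\omega_1\mid x_1]=-m(x_1)$. In the identity
\[
2\sum_i\omega_i=\sum_i\big(\omega_i-m(x_{i-1})\big)+\sum_i\big(\omega_i+m(x_i)\big)+m(x_0)-m(x_J),
\]
the first sum on the right is a martingale, and the second is a martingale in reversed time. For $p\ge2$, matrix martingale differences satisfy $\nn{\sum d_i}_p^2\le(p-1)\sum\nn{d_i}_p^2$ \cite{RX}. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{flat}}

Put $Z=Z_2-Z_1$. We first show that when $w$ has the law $\QQ$ of Lemma \ref{doob},
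\begin{equation}\label{linear}
\nn{S_w}_4\le C\sqrt j,\qquad\nn{w(t_1)^{-1}w(t_2)-1-S_wZ}_2\le Cj\sigma^2=C\delta .
\end{equation}

Enlarge the state by a pair $(g_i,g_i')\in G^2$. It starts from an independent Haar element and moves by $(g_i,g_i')=\mathbf s_i(g_{i-1},g_{i-1}')$. The enlarged chain is reversible. So is the chain obtained by grouping the steps into blocks of a fixed length.

We have $V_{2i-1}g_0=a_i''g_{i-1}$ and $V_{2i}g_0=a_i'^{-1}g_i$. Reversing the $i$-th transition exchanges these two matrices. Thus
\[
\Ad(g_0^{-1})S_w=\sum_{i=1}^j\Big(\Ad\big((V_{2i}g_0)^{-1}\big)-\Ad\big((V_{2i-1}g_0)^{-1}\big)\Big)
\]
is a sum to which Lemma \ref{markov} applies. This gives the first bound in \eqref{linear}.

For the second bound put $\zeta_i=g_i^{-1}g_i'$, $z_{k,l}=\zeta_l\zeta_k^{-1}$ and $y_{k,l}=\frac12(z_{k,l}-z_{k,l}^*)$. Then $y_{l,k}=-y_{k,l}$ and $z_{0,j}=g_0^{-1}w(t_1)^{-1}w(t_2)g_0$. Since $t_2t_1^{-1}=1+Z+O(\sigma^2)$ in operator norm,
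\[
z_{i-1,i}=1+g_0^{-1}\big(V_{2i}^{-1}ZV_{2i}-V_{2i-1}^{-1}ZV_{2i-1}\big)g_0+O(\sigma^2).
\]
As $Z$ is skew-Hermitian, we obtain
\begin{equation}\label{onestep}
\Big\|\sum_{i=1}^jy_{i-1,i}-g_0^{-1}(S_wZ)g_0\Big\|\le Cj\sigma^2 .
\end{equation}
Lemma \ref{markov}, applied to $\omega_i=\zeta_i-\zeta_{i-1}$, gives
\begin{equation}\label{diffusive}
\nn{z_{k,l}-1}_4\le C\sigma\sqrt{l-k}.
\end{equation}

For a dyadic interval $[k,l]\subset[0,j]$ of length $L\ge2$ and midpoint $m$, consider the defect $y_{k,l}-y_{k,m}-y_{m,l}$. It changes sign when the block is reversed. Since $z_{k,l}=z_{m,l}z_{k,m}$, it is the skew-Hermitian part of $(z_{m,l}-1)(z_{k,m}-1)$. By \eqref{diffusive} and H\"older's inequality, its norm $\nn\cdot_2$ is at most $C\sigma^2L$. Lemma \ref{markov}, applied to blocks of length $L$, bounds the sum of these $j/L$ defects by $C\sigma^2\sqrt{jL}$. Summing over $L=2,4,\dots,j$, we get
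\[
\nn{y_{0,j}-\textstyle\sum_iy_{i-1,i}}_2\le Cj\sigma^2 .
\]
Finally $z_{0,j}-1-y_{0,j}=-\frac12|z_{0,j}-1|^2$, and this has norm $\nn\cdot_2$ at most $Cj\sigma^2$ by \eqref{diffusive}. Together with \eqref{onestep}, these bounds prove \eqref{linear}.

Both terms on the left in Lemma \ref{doob} are nonnegative, so each is at most $12H$. Let $\mathcal W$ be the set of words that satisfy
\[
\Phi(\mathbf w)\ge e^{-48H},\qquad\|S_w\|_4\le C\sqrt j,\qquad\|w(t_1)^{-1}w(t_2)-1-S_wZ\|_2\le C\delta .
\]
If $C$ is large, Markov's inequality and \eqref{linear} give $\QQ(\mathcal W)\ge\frac12$. The bound on the relative entropy gives $\QQ(\mathcal W)\log(1/\PP(\mathcal W))\le12H+\log2$. Hence $\PP(\mathcal W)\ge e^{-26H}$.

For $w\in\mathcal W$, the definition of $\Phi$ gives
\[
\prob(|\mathbf u-\mathbf w|\le7\delta)\ge e^{-48H}-e^{-49H}\ge e^{-49H}.
\]
So any set of such points $\mathbf w$ with mutual distances greater than $14\delta$ has at most $e^{49H}$ elements. We can therefore partition $\mathcal W$ into at most $e^{49H}$ classes, on each of which $|\mathbf w-\tilde{\mathbf w}|\le28\delta$. By the Cauchy--Schwarz inequality, two independent words of law $\PP$ lie in the same class with probability at least $e^{-52H-49H}$. In that case
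\[
\|w(t_1)^{-1}w(t_2)-\tilde w(t_1)^{-1}\tilde w(t_2)\|_2\le56\delta ,
\]
and both inequalities of the proposition hold.\qed

\section{Proof of Theorem \ref{key}}\label{sec:key}

Let $\nu_1,\nu_2,h,j$ be as in the theorem. We first choose $\e\le10^{-4}$, then a constant $\gamma$, and finally $K'$, all depending only on $K$. Put
\[
\eta=\delta_K(h)/6,\qquad\rho=e^{-10}\eta^{20},\qquad\text{so that}\quad\log(1/\rho)\le CK(1+h/n^2).
\]

\subsection{The derivative has large rank}

\begin{lem}\label{rank}
If $\e$ is small enough, there is $\gamma>0$ such that the following holds for all large $n,h$ and every $t_1\in G$. Let $w,\tilde w$ be independent words and $S=S_w-S_{\tilde w}$. Outside an event of probability $e^{-jh/80}$, if $\|S\|_4\le C_0\sqrt j$, then $S$ has at least $\gamma n^2$ singular values that are at least $\rho\sqrt j/4$.
\end{lem}

\begin{proof}
Let $E\subset M_n(\C)$ be a complex subspace of dimension at most $J=4j$. The unitaries within $\eta$ of $E$ are covered by $(3/\eta)^{8j}\le\exp(C\e Kh)$ balls of radius $2\eta$. For small $\e$, Lemma \ref{balls} gives
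\begin{equation}\label{subspace}
\nu_i\{a:\operatorname{dist}(a,E)\le\eta\}\le e^{-h/5}.
\end{equation}

List the matrices $V_k$ of $w$, followed by those of $\tilde w$, as $V_1,\dots,V_J$. Then $S=\sum_k\epsilon_k\Ad(V_k^{-1})$ with signs $\epsilon_k$. Call $k$ \emph{bad} if $V_k$ is within $\eta$ of the span of $V_1,\dots,V_{k-1}$. Reveal the entries of the letters from right to left, first for $w$ and then for $\tilde w$. Each $V_k$ has the form $XaY$, where $a$ is a new variable of law $\nu_1$ or $\nu_2$, and the unitaries $X,Y,V_1,\dots,V_{k-1}$ are already known. By \eqref{subspace}, the probability that more than $J/10$ indices are bad is at most $2^Je^{-Jh/50}\le e^{-jh/20}$.

Suppose that at most $J/10$ indices are bad. The Gram matrix of the remaining $V_k$ has determinant at least $\eta^{2J}=\rho^{J/10}e^J$ and trace at most $J$. So at most $J/10$ of its eigenvalues are less than $\rho$. By interlacing, the full Gram matrix $\Gamma=(\tr V_k^*V_l)_{k,l}$ satisfies $\Gamma\ge\rho R$ for a projection $R$ of rank at least $0.8J$. With $D=\operatorname{diag}(\epsilon_k)$ we obtain
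\[
\|S\|_2^2=\sum_{k,l}\epsilon_k\epsilon_l|\tr V_k^*V_l|^2=\Tr(\Gamma D\Gamma D)\ge\rho^2\Tr(RDRD)\ge\rho^2(2\Tr R-J)>\rho^2j .
\]
Thus $\prob(\|S\|_2\le\rho\sqrt j)\le e^{-jh/20}$.

\textbf{Case 1: $h\le n^2$.} Here $\rho$ is bounded below in terms of $K$. Let $\vartheta$ be the proportion of singular values of $S$ that are at least $\rho\sqrt j/4$. Then $\|S\|_2^2\le\rho^2j/16+\sqrt\vartheta\,\|S\|_4^2$. So $\|S\|_2>\rho\sqrt j$ and $\|S\|_4\le C_0\sqrt j$ imply $\vartheta\ge c\rho^4$.

\textbf{Case 2: $h>n^2$.} Since $S_w$ and $S_{\tilde w}$ are independent and have the same law, $S_w$ lies in any given ball of radius $\rho\sqrt j/2$ with probability at most $e^{-jh/40}$. Conditioning on $\tilde w$, the same holds for $S$. Suppose that $\|S\|_4\le C_0\sqrt j$ and that the conclusion fails. Then $S$ is within $\rho\sqrt j/4$ of an operator $S'$ of rank at most $\gamma n^2$ with $\|S'\|_2\le C_0\sqrt j$. By \eqref{lowrank}, such $S$ are covered by
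\[
(C/\rho)^{C\gamma n^4}\le\exp(C\gamma Kn^2h)
\]
balls of radius $\rho\sqrt j/2$. As $j>\e n^2/2$, this number is at most $e^{jh/80}$ when $\gamma$ is small. A union bound finishes the proof.
\end{proof}

\subsection{Perturbing the conjugator}

Let $h\le H\le\e jh$, and put $\delta=\delta_{K'}(H)$, $\varphi=\varphi_{K',H}$ and $\sigma=\sqrt{\delta/j}$. Suppose for a contradiction that $\E\varphi(W_j)>e^{-H}$.

Consider the centered Gaussian law on $(\mathfrak{su}(n),\|\cdot\|_2)$ with variance $\sigma^2/n^2$ in each direction. For large $n$, it gives probability at least $\frac12$ to the matrices of operator norm at most $3\sigma$. Let $Z_1,Z_2$ be independent, each with this law conditioned on that set. Let $t$ be an independent Haar element and $t_i=e^{Z_i}t$. Then $t_1,Z_1,Z_2$ are independent, and $t_2=e^{Z_2}e^{-Z_1}t_1$.

Given $t$, the elements $t_1,t_2$ are independent and have the same law. By the Cauchy--Schwarz inequality,
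\[
\E\,\varphi(w(t_1))\,\varphi(w(t_2))\ge\big(\E\,\varphi(W_j)\big)^2>e^{-2H}.
\]
Hence the hypothesis of Proposition \ref{flat} holds for a set of $(t_1,Z_1,Z_2)$ of probability at least $e^{-3H}$. Taking probability over all the variables, we obtain
\begin{equation}\label{lower}
\prob\Big(\|S\|_4\le C_0\sqrt j\ \text{ and }\ \|S(Z_2-Z_1)\|_2\le C_0\delta\Big)\ge e^{-104H}.
\end{equation}

We now bound the same probability from above. Condition on $t_1,w,\tilde w$ and $Z_1$, and suppose that $S$ has at least $k=\lceil\gamma n^2\rceil$ singular values that are at least $\rho\sqrt j/4$. The operator $S$ kills the scalars, and on traceless matrices it is the complexification of its restriction to $\mathfrak{su}(n)$. So this restriction has the same nonzero singular values as $S$.

The event $\|S(Z_2-Z_1)\|_2\le C_0\delta$ therefore forces the projection of $Z_2$ onto a fixed $k$-dimensional subspace to lie in a fixed ball of radius $4C_0\delta/(\rho\sqrt j)=4C_0\sigma\sqrt\delta/\rho$. Bounding the Gaussian density by its maximum, this has probability at most
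\[
2\Big(\frac{C\sqrt\delta}{\rho\sqrt\gamma}\Big)^{k}.
\]
Since $H\ge h$, the expression in brackets is at most $\exp\big(-\frac{K'}4(1+H/n^2)\big)$ when $K'$ is large. By Lemma \ref{rank}, the probability in \eqref{lower} is at most
\[
e^{-jh/80}+2e^{-\gamma K'H/4}\le3e^{-125H},
\]
where we used $H\le10^{-4}jh$ and took $K'\ge500/\gamma$. This contradicts \eqref{lower} and proves Theorem \ref{key}.\qed

\end{document}
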